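\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}
\newtheorem{example}[equation]{Example}
\newtheorem{problem}[equation]{Problem}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Gc}{\mathcal{G}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inert}{Inert}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\OS}{OS}
\DeclareMathOperator{\GY}{GY}
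\DeclareMathOperator{\SGCC}{SGCC}
\renewcommand{\bar}{\overline}

\title{The Extension Problem for Periodic Points of $\Z^d$ Shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a full $\Z^d$ shift. We determine, for every dimension and every alphabet, which permutations of finitely many periodic points of $X$ extend to automorphisms. For $d=1$ the answer is given by the sign-gyration relations of Boyle--Krieger and Kim--Roush--Wagoner. We prove a vector-valued relation for each finite-index subgroup of $\Z^d$, which holds for the inert automorphisms of any $\Z^d$ shift of finite type. For full shifts we show that inertness is detected by an index in a free abelian group of finite rank, and that the index and these relations account for all obstructions to extension. For shifts of finite type with a safe symbol, the relations describe the inert actions on periodic points up to finite index.
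\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma=\Z^d$, let $A$ be an alphabet of $n\ge 2$ symbols, and let $X\subset A^\Gamma$ be a shift of finite type (SFT). An \emph{automorphism} of $X$ is a homeomorphism commuting with the translations $\sigma_v$, $v\in\Gamma$. The automorphisms of the full shift $A^\Gamma$ are the reversible cellular automata.

One way to study $\Aut(X)$ is through its action on periodic points. Call a finite-index subgroup $\Lambda\subset\Gamma$ a \emph{lattice}, and let $P_\Lambda$ be the set of points of $X$ whose stabilizer is exactly $\Lambda$. This is a finite set on which $\Gamma/\Lambda$ acts freely, and every automorphism permutes it. The basic question about this action is the following.

\begin{problem}[The extension problem]\label{prob}
Which shift-commuting permutations of a finite invariant subset of $X$ are restrictions of automorphisms of $X$?
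\end{problem}

Let $w$ be a shift-commuting permutation of $P_\Lambda$. Choose orbit representatives $x_1,\dots,x_N$ and write $w(x_i)=\sigma_{q_i}x_{\nu(i)}$. Then $w$ has two abelian invariants:
\begin{enumerate}
\item its \emph{sign} $s_\Lambda(w)\in\Z/2$, the parity of the permutation $\nu$;
\item its \emph{gyration} $g_\Lambda(w)=\sum_i q_i\in\Gamma/\Lambda$.
\end{enumerate}
Both are homomorphisms and are independent of the representatives. We set both equal to zero if $P_\Lambda$ is empty.

For $d=1$, Problem~\ref{prob} goes back to a question of Williams about permuting fixed points. Boyle and Krieger \cite{BK} introduced the gyration and found relations between gyrations and signs. Kim, Roush and Wagoner \cite{KRW1} proved that these relations hold for every \emph{inert} automorphism, meaning one which acts trivially on Krieger's dimension group. This theorem underlies the counterexamples to Williams' conjecture \cite{KR}. For mixing SFTs there are no further constraints on inert automorphisms \cite{BF,KRW2}. In particular, Problem~\ref{prob} is solved for one-dimensional full shifts.

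Automorphism groups in dimension $d\ge2$ have been studied by Ward \cite{Ward}, Kari \cite{Kari}, Hochman \cite{Hochman} and Salo \cite{Salo}, among others. To our knowledge, Problem~\ref{prob} has remained open there even for $\{0,1\}^{\Z^2}$. One can apply the one-dimensional relations to every subsystem which is periodic in $d-1$ directions, but this loses information when $\Gamma/\Lambda$ is not cyclic (see Section~\ref{sec:example}). In this paper we find the missing relations and solve the problem for all full shifts.

More precisely, define a \emph{cylinder} to be a pair $(C,t)$, where $C\subset\Gamma$ is a subgroup of rank $d-1$ and $t\in\Gamma$ generates $\Gamma/C$ modulo torsion. The fixed set $X^C$, with the map $\sigma_t$, is a one-dimensional SFT. We call $\varphi\in\Aut(X)$ \emph{inert} if it is inert on $(X^C,\sigma_t)$ for every cylinder, and write $\Inert(X)$ for the group of such automorphisms. For each lattice $\Lambda$ put
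\begin{equation}\label{eq:kappa}
\kappa_\Lambda(w)=g_\Lambda(w)+\sum_{M}s_M(w)\,\iota(M/\Lambda)\ \in\ \Gamma/\Lambda .
\end{equation}
Here $M$ runs over the lattices containing $\Lambda$ for which $M/\Lambda$ is a nontrivial cyclic $2$-group, and $\iota(M/\Lambda)$ is the element of order two in that group. We prove:

\begin{theorem}\label{thm:relations}
Let $X$ be any $\Z^d$ shift of finite type. If $\varphi\in\Inert(X)$, then $\kappa_\Lambda(\varphi)=0$ for every lattice $\Lambda$.
\end{theorem}

Inertness is a condition on infinitely many cylinders when $d\geq 2$. For a full shift it reduces to finitely many conditions. Let $U_n$ be the subgroup of the positive rationals generated by the primes dividing $n$. Write $A$ as a product of alphabets of prime size, and select one factor of size $p$ for each prime $p\mid n$. For $a=\sum_p v_p\otimes p\in\Gamma\otimes U_n$, the \emph{partial shift} $\sigma^a$ translates the selected factor of size $p$ by $v_p$, for each $p$, and leaves the other factors alone.

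\begin{theorem}\label{thm:index}
For $X=A^\Gamma$ there is an exact sequence
\[
1\longrightarrow\Inert(X)\longrightarrow\Aut(X)\xrightarrow{\ \ind\ }\Gamma\otimes U_n\longrightarrow 0
\]
with $\ind(\sigma^a)=a$.
\end{theorem}

Kari \cite{Kari} constructed an index of this kind for $d\le2$, and Freedman and Hastings \cite{FH} study a related one for quantum cellular automata. What we need from Theorem~\ref{thm:index} is that, in every dimension, one index governs all cylinders, including those which are thin compared with the range of the automorphism.

Call a finite set $\Lc$ of lattices \emph{closed} if it contains every lattice which contains one of its members, and put $P_\Lc=\bigsqcup_{\Lambda\in\Lc}P_\Lambda$. Every finite invariant set lies in some such $P_\Lc$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X=A^\Gamma$, let $\Lc$ be a closed set of lattices, and let $a\in\Gamma\otimes U_n$. A shift-commuting permutation $w$ of $P_\Lc$ extends to an automorphism of $X$ of index $a$ if and only if
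\[
\kappa_\Lambda(w)=\kappa_\Lambda(\sigma^a)\qquad\text{for all }\Lambda\in\Lc .
\]
\end{theorem}

The right-hand side is computed in Lemma~\ref{lem:partial}. If $n$ is prime, the partial shifts are just the translations, and the criterion is especially simple.

\begin{corollary}\label{cor:prime}
Suppose that $X=A^\Gamma$ with $n$ prime, and let $N_\Lambda$ be the number of orbits in $P_\Lambda$. Then $w$ extends to an automorphism if and only if there is a vector $v\in\Z^d$ such that $\kappa_\Lambda(w)\equiv N_\Lambda v \pmod\Lambda$ for all $\Lambda\in\Lc$.
\end{corollary}

For example, there are $512$ shift-commuting permutations of the binary configurations on the $2\times2$ torus, and exactly $64$ of them come from reversible cellular automata of the plane (Example~\ref{ex:64}).

Our construction of automorphisms also applies to other shifts. A symbol $0$ is \emph{safe} for $X$ if changing any coordinates of a point of $X$ to $0$ always gives a point of $X$. The hard square shift is an example.

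\begin{theorem}\label{thm:safe}
Let $X$ be a $\Z^d$ shift of finite type with a safe symbol. There is a number $k_0$ with the following property. Let $\Lc$ be closed, and let $w$ be a shift-commuting permutation of $P_\Lc$ which is the identity on $P_\Lambda$ whenever $[\Gamma:\Lambda]\le k_0$. Then $w$ extends to an inert automorphism if and only if $\kappa_\Lambda(w)=0$ for all $\Lambda\in\Lc$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:safe} implies that the closure of $\Inert(X)$ in the group of all shift-commuting permutations of the periodic points has finite index in $\bigcap_\Lambda\ker\kappa_\Lambda$. For full shifts the two groups are equal. We do not prove a converse to Theorem~\ref{thm:relations} for general SFTs.
\end{remark}

To prove Theorem~\ref{thm:relations} we divide each $X^C$ by the finite group of rotations of the cylinder. The action need not be free, and the quotient need not be a subshift. Our main lemma says that the one-dimensional relations hold on the quotient nonetheless. This gives a vanishing sum of terms $\kappa_M$ over several lattices $M$ of equal index, and an induction on the exponent of $\Gamma/M$ separates the terms. The one substantial result that we quote is the Factorization Theorem of \cite{KRW1,KR}.

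Section~\ref{sec:prelim} recalls the one-dimensional theory and proves the lemma on quotients. Section~\ref{sec:example} illustrates the method on a square torus, and Section~\ref{sec:relations} proves Theorem~\ref{thm:relations}. We construct the index in Section~\ref{sec:index} and prove Theorems~\ref{thm:main} and~\ref{thm:safe} in Section~\ref{sec:construct}. Section~\ref{sec:questions} lists some open questions.

\begin{notation}
Our convention is $(\sigma_vx)(u)=x(u+v)$. For a cylinder $(C,t)$, we let $\pi\colon\Gamma\to\Z$ be the homomorphism with $\pi(C)=0$ and $\pi(t)=1$, and we put $K=\ker\pi$ and $H=K/C$. Thus $\Gamma/C=H\times\Z t$, and $X^C$ is an SFT inside $(A^H)^\Z$.
\end{notation}

\section{One-Dimensional Shifts and Their Quotients}\label{sec:prelim}

We take \cite{LM} as our reference for standard facts. Graphs are assumed to have no sources or sinks.

\subsection{The Factorization Theorem}

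A square matrix $T$ over the nonnegative integers defines a directed graph and its edge shift $Y_T$. The \emph{vertex of $y$ at time $i$} is the initial vertex of the edge $y_i$. The \emph{dimension group} $D(T)$ is the direct limit of the group of integer row vectors under multiplication by $T$. We write its elements as $[u,k]$, with $[u,k]=[uT,k+1]$.

A \emph{$k$-ray} is the set of points which agree with a given point $y$ in all coordinates less than $k$. Its class in $D(T)$ is $[e_a,k]$, where $e_a$ is the basis vector of the vertex of $y$ at time $k$. This extends additively to finite disjoint unions of rays. A conjugacy $\varphi$ takes such unions to such unions, and induces an isomorphism $\hat\varphi$ of dimension groups with $\hat\varphi[U]=[\varphi(U)]$; see \cite{Krieger} or \cite[\S7.5]{LM}. An automorphism is inert if $\hat\varphi$ is the identity. This does not depend on the presentation.

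Suppose that $T=RS$ and $T'=SR$, with $R$ and $S$ nonnegative integer matrices. Identify the edges of $T$ with paths $rs$, and those of $T'$ with paths $sr$, respecting endpoints. The map $(r_is_i)_i\mapsto(s_ir_{i+1})_i$ is an \emph{elementary conjugacy} $c\colon Y_T\to Y_{T'}$. However the identifications are chosen, it has two properties:
\begin{enumerate}
\item[(E1)] $\hat c[u,k]=[uR,k]$;
\item[(E2)] if $y$ and $c(y)$ have vertices $a$ and $b$ at time $0$, then $R_{ab}>0$.
\end{enumerate}

Now let $P$ be a $\Z$-set with finitely many orbits of each finite size, and let $w$ be an automorphism of $P$. Write $\OS_m(w)\in\Z/2$ and $\GY_m(w)\in\Z/m$ for the sign and gyration of $w$ on the points of least period $m$, and set
\[
\SGCC_m(w)=\GY_m(w)+\frac m2\sum_{j\ge1,\ 2^j\mid m}\OS_{m/2^j}(w)\ \in\ \Z/m .
\]
For odd $m$ the second term is omitted. This is \eqref{eq:kappa} for $d=1$. It is additive over decompositions of $P$ into subsets invariant under $\Z$ and $w$.

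\begin{theorem}[{\cite{KRW1}, \cite[Theorem 6.2]{KR}}]\label{thm:KRW}
Let $T$ be a square matrix over the nonnegative integers, and let $\psi$ be an inert automorphism of $Y_T$. Then $\SGCC_m(\psi)=0$ for all $m\ge1$.
\end{theorem}

The version in \cite{KR} does not assume that $T$ is irreducible, and we use it in this generality.

\subsection{Markov Partitions}\label{sec:markov}

We recall Williams' decomposition of conjugacies \cite{Williams} in the language of partitions, as in \cite{Wagoner}. Let $(Y,\sigma)$ be a nonempty one-dimensional SFT and $\alpha$ a partition of $Y$ into nonempty clopen sets. Write $\alpha(y)$ for the atom containing $y$, write $\alpha\le\beta$ if $\beta$ refines $\alpha$, and put $\alpha_I=\bigvee_{i\in I}\sigma^{-i}\alpha$ for an interval $I\subset\Z$.

Let $T_\alpha$ be the zero-one matrix whose $(a,a')$ entry is $1$ when $a\cap\sigma^{-1}a'\ne\emptyset$. The partition is \emph{Markov} if the itinerary map $y\mapsto(\alpha(\sigma^iy))_i$ is a bijection from $Y$ to the set of bi-infinite paths of $T_\alpha$. If the itinerary map of $\alpha$ is injective, then $\alpha_I$ is Markov for all sufficiently long $I$.

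Suppose that $\alpha$ is Markov and that
\[
\alpha\le\beta\le\alpha\vee\sigma^{-1}\alpha\qquad\text{or}\qquad\alpha\le\beta\le\sigma\alpha\vee\alpha .
\]
We then call $\beta$ a \emph{splitting} of $\alpha$. It is again Markov. Put $(\gamma,\delta)=(\alpha,\beta)$ in the first case and $(\gamma,\delta)=(\beta,\alpha)$ in the second. For $a\in\gamma$ and $b\in\delta$, define zero-one matrices by
\begin{equation}\label{eq:RS}
R_{ab}=1\iff a\cap b\ne\emptyset,\qquad S_{ba}=1\iff b\cap\sigma^{-1}a\ne\emptyset .
\end{equation}
Then $T_\gamma=RS$ and $T_\delta=SR$, and the elementary conjugacy sends the $\gamma$-itinerary of each point to its $\delta$-itinerary. These are the usual out- and in-splittings \cite[\S2.4]{LM}.

\subsection{A Lemma on Quotients}

Let a finite group $H$ act on finite sets $V$ and $V'$, and let $R$ be an $H$-invariant $V\times V'$ matrix. Define a matrix indexed by the orbits:
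\[
\bar R_{Ha,Hb}=\sum_{b'\in Hb}R_{ab'} .
\]
This is the matrix of the induced map $\Z[V]_H\to\Z[V']_H$ on coinvariants. In particular $\bar{RS}=\bar R\,\bar S$. Since coinvariants commute with direct limits, we also have $D(\bar T)=D(T)_H$.

Fiebig \cite{Fiebig} used such reduced matrices to compute the zeta function of a quotient. Silver and Williams \cite{SW} showed that the reduced shift is an invariant of the action. The next proof refines these ideas so as to follow an automorphism and its action on periodic points.

\begin{lemma}\label{lem:quotient}
Let a finite group $H$ act by automorphisms on a one-dimensional SFT $Y$. Let $\varphi$ be an inert automorphism of $Y$ commuting with $H$, and let $\bar\varphi$ be the induced automorphism of the $\Z$-set $\Per(Y)/H$. Then $\SGCC_m(\bar\varphi)=0$ for all $m$.
\end{lemma}

\begin{proof}
We may assume that $Y$ is nonempty. Fix $N$, and put
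\[
F=\{y\in Y\mid \sigma^my\in Hy\text{ for some }1\le m\le N\}.
\]
This set is finite and is preserved by $\sigma$, $H$ and $\varphi$. The set $F/H$ consists of the points of $\Per(Y)/H$ of least period at most $N$. By Theorem~\ref{thm:KRW}, it suffices to find an inert automorphism $\psi$ of an edge shift whose action on the points of least period at most $N$ is isomorphic to that of $\bar\varphi$ on $F/H$.

Call a Markov partition \emph{good} if $H$ permutes its atoms and each atom contains at most one point of $F$. To obtain one, start with a partition which separates $F$ and has injective itinerary map, take the join of its $H$-translates, and pass to long blocks.

\emph{Step 1: short orbits of the reduced shift.} Let $\alpha$ be good, let $a\in\alpha$, and let $m\le N$. The diagonal entry of $\bar T_\alpha^{\,m}$ at $Ha$ counts the paths $a=a_0,a_1,\dots,a_m$ of $T_\alpha$ with $a_m\in Ha$. Given such a path, choose $h$ with $a_m=ha_0$ and extend the path by the rule $a_{i+m}=ha_i$. The result is the itinerary of a point $y\in a$ with $\sigma^my=hy$. Since $a$ contains at most one point of $F$, the path is unique. Thus the diagonal entry is $1$ if $a$ contains a point $y$ with $\sigma^my\in Hy$, and is $0$ otherwise.

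Let $Hy\in F/H$ have least period $m$. Define $\theta_\alpha(Hy)\in Y_{\bar T_\alpha}$ by repeating the unique closed path of length $m$ at $H\alpha(y)$. Its vertex at time $i$ is $H\alpha(\sigma^iy)$, and $\theta_\alpha$ commutes with the shift.

The vertex $H\alpha(y)$ determines $Hy$, because $\alpha(y)=h\alpha(y')$ with $y,y'\in F$ implies $y=hy'$. So $\theta_\alpha$ is injective. A closed path of any length $m'\le N$ starts at some vertex $H\alpha(y)$ with $\sigma^{m'}y\in Hy$. The least period of $Hy$ then divides $m'$, and by uniqueness the path is an initial segment of $\theta_\alpha(Hy)$. Therefore $\theta_\alpha$ is an isomorphism from $F/H$ onto the set of points of $Y_{\bar T_\alpha}$ of least period at most $N$.

\emph{Step 2: splittings.} Let $\beta$ be an $H$-invariant splitting of a good partition $\alpha$. It is also good. With the notation of \eqref{eq:RS}, we have $\bar T_\gamma=\bar R\,\bar S$ and $\bar T_\delta=\bar S\,\bar R$. Let $\bar c$ be any elementary conjugacy for this factorization. We claim that $\bar c\,\theta_\gamma=\theta_\delta$.

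Let $y\in F$. By Step 1, $\bar c\,\theta_\gamma(Hy)=\theta_\delta(Hy')$ for some $y'\in F$. By (E2), the atom $\gamma(y)$ meets $\delta(hy')$ for some $h\in H$. Both $\gamma$ and $\delta$ refine $\alpha$, so $\alpha(y)=\alpha(hy')$. Hence $y=hy'$, as claimed.

\emph{Step 3: the automorphism $\psi$.} Fix a good partition $\alpha$. Then $\alpha'=\varphi^{-1}\alpha$ is also good. Choose $r$ with $\alpha'\le\alpha_{[-r,r]}$ and $\alpha\le\alpha'_{[-r,r]}$, and consider the chain
\[
\alpha\ \le\ \alpha_{[-r,r]}=\alpha_{[-r,r]}\vee\alpha'_{[0,0]}\ \le\ \alpha_{[-r,r]}\vee\alpha'_{[-2r,2r]}=\alpha'_{[-2r,2r]}\ \ge\ \alpha' .
\]
Lengthening an interval by one step at a time expresses each refinement as a sequence of splittings between good partitions. Finally, $a\mapsto\varphi(a)$ is an $H$-equivariant isomorphism from the graph of $\alpha'$ to that of $\alpha$. It sends the $\alpha'$-itinerary of $y$ to the $\alpha$-itinerary of $\varphi(y)$. We have thus written $\varphi$, acting on $Y_{T_\alpha}$, as a composite of elementary conjugacies, their inverses, and a graph isomorphism.

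Replace every matrix in this composite by its reduction, and let $\psi$ be the resulting automorphism of $Y_{\bar T_\alpha}$. By (E1), $\hat\psi$ is the map induced by $\hat\varphi$ on $D(T_\alpha)_H$. Hence $\psi$ is inert. By Step 2, the reduced splittings carry $\theta_\alpha(Hy)$ to $\theta_{\alpha'}(Hy)$. The reduced graph isomorphism carries this to $\theta_\alpha(H\varphi(y))$, as one sees from the vertex at time $0$. So $\psi\theta_\alpha=\theta_\alpha\bar\varphi$.
\end{proof}

\section{The Method on a Square Torus}\label{sec:example}

Before the general proof, we treat the simplest new case. Let $d=2$, let $p$ be an odd prime, and let $\Lambda=p\Z^2$. Here Theorem~\ref{thm:relations} says that $g_\Lambda(\varphi)=0$ for inert $\varphi$.

This is not a consequence of the relations of Theorem~\ref{thm:KRW} on the systems $(X^C,\sigma_t)$. Indeed, let $w$ translate one orbit in $P_\Lambda$ by a nonzero element of $(\Z/p)^2$ and fix all other periodic points. In any $X^C$ containing this orbit, it breaks into $p$ orbits of $\sigma_t$, each of length $p$. The map $w$ has order $p$, and it either rotates these orbits by equal amounts or permutes them cyclically. In both cases every $\OS_m(w)$ and $\GY_m(w)$ vanishes. Yet $g_\Lambda(w)\ne0$.

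Now let $\varphi$ be inert. If $\Gamma/M$ is cyclic of odd order, then $g_M(\varphi)=0$. This is Theorem~\ref{thm:KRW} on $X^C$, where $C$ is generated by a vector of $M$ which is primitive in $\Gamma$.

Next take $C=\Z(p,0)$ and $t=(0,1)$, so that $H=\Z/p$. The points of least period $p$ in $\Per(X^C)/H$ come from the lattices
\[
\langle(1,0),(0,p)\rangle\qquad\text{and}\qquad\langle(p,0),(h,p)\rangle,\quad 0\le h<p .
\]
By Lemma~\ref{lem:quotient}, the second coordinates of their gyrations add up to zero modulo $p$. All of these lattices have cyclic quotient, except for the one with $h=0$, which is $\Lambda$. So the second coordinate of $g_\Lambda(\varphi)$ vanishes. Exchanging the axes shows that the first one does too.

\section{Proof of Theorem~\ref{thm:relations}}\label{sec:relations}

Fix $\varphi\in\Inert(X)$, and write $g_M$, $s_M$ and $\kappa_M$ for its invariants. Given a cylinder $(C,t)$ and $m\ge1$, let $\Lc(C,m)$ be the set of lattices $M$ with $M\cap K=C$ and $\pi(M)=m\Z$. These are the lattices
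\begin{equation}\label{eq:Mh}
M_h=C+\Z(mt+h),\qquad h\in H,
\end{equation}
and each has index $m|H|$. For each of them $\pi$ induces a map $\Gamma/M\to\Z/m$, which we also call $\pi$.

\begin{lemma}\label{lem:sum}
We have $\sum_{M\in\Lc(C,m)}\pi(\kappa_M)=0$ in $\Z/m$.
\end{lemma}

\begin{proof}
For $C\subset C'\subset K$, let $Z_{C'}$ be the set of periodic points whose stabilizer meets $K$ in exactly $C'$. There is a decomposition, invariant under $\sigma_t$ and $\varphi$,
\[
\Per(X^C)/H=\bigsqcup_{C\subset C'\subset K}Z_{C'}/K .
\]
By Lemma~\ref{lem:quotient}, $\SGCC_m$ vanishes for the action of $\varphi$ on the left-hand side. This holds for every finite-index subgroup $C$ of $K$. By induction on $[K:C]$, it therefore vanishes for the action on $Z_C/K$.

The points of least period $k$ in $Z_C/K$ form the union of the sets $P_M/K$ for $M\in\Lc(C,k)$. The $\sigma_t$-orbits in $P_M/K$ correspond to the $\Gamma$-orbits in $P_M$, and $\sigma_v$ acts on $P_M/K$ as $\sigma_t^{\pi(v)}$. Consequently
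\begin{equation}\label{eq:sum}
\sum_{M\in\Lc(C,m)}\pi(g_M)+\frac m2\sum_{j\ge1,\ 2^j\mid m}\ \sum_{M'\in\Lc(C,m/2^j)}s_{M'}=0 .
\end{equation}

It remains to match the sign terms with those in \eqref{eq:kappa}. Let $M\in\Lc(C,m)$, and let $M'/M$ be a nontrivial cyclic $2$-group. The element $\pi(\iota(M'/M))$ is nonzero exactly when $\pi$ is injective on $M'/M$, and it then equals $m/2$. The kernel of $\pi$ on $M'/M$ is $((M'\cap K)+M)/M$. So injectivity means that $M'\cap K=C$, that is, that $M'\in\Lc(C,m/2^j)$ for some $j\ge1$.

Conversely, each $M'\in\Lc(C,m/2^j)$ contains exactly one member $M$ of $\Lc(C,m)$, namely $M'\cap\pi^{-1}(m\Z)$, and $M'/M$ is cyclic of order $2^j$. Thus the left-hand side of \eqref{eq:sum} is $\sum_M\pi(\kappa_M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relations}]
We fix the index of $\Lambda$ and use descending induction on the exponent $m$ of $\Gamma/\Lambda$, which is bounded by the index. So assume that $\kappa_M=0$ for every lattice $M$ of the same index for which $\Gamma/M$ has exponent greater than $m$.

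Let $\pi\colon\Gamma\to\Z$ be any surjection with $\pi(\Lambda)=m\Z$. Choose $t$ with $\pi(t)=1$, and put $C=\Lambda\cap\ker\pi$. Since $mt\in\Lambda$, we have $\Lambda=M_0$ in the notation of \eqref{eq:Mh}. If $h\ne0$, then $mt\notin M_h$, so the order of $t$ in $\Gamma/M_h$ is a proper multiple of $m$. By induction $\kappa_{M_h}=0$. Lemma~\ref{lem:sum} now gives $\pi(\kappa_\Lambda)=0$ in $\Z/m$.

There are enough such $\pi$ to detect $\kappa_\Lambda$. Choose a basis $e_1,\dots,e_d$ of $\Gamma$ with $\Lambda=\bigoplus m_i\Z e_i$, where each $m_i$ divides $m_d=m$. The homomorphisms
\[
e_d^*\qquad\text{and}\qquad e_d^*+(m/m_i)\,e_i^*\quad(i<d)
\]
are surjective and send $\Lambda$ onto $m\Z$. A vector which all of them send into $m\Z$ lies in $\Lambda$. Hence $\kappa_\Lambda=0$.
\end{proof}

\section{The Index of an Automorphism}\label{sec:index}

In this section $X=A^\Gamma$. For a cylinder $(C,t)$, the system $X^C$ is the full shift on $n^{|H|}$ symbols. Its dimension group is $\Z[1/n]$, and a $k$-ray has class $n^{-k|H|}$. An automorphism $\varphi$ acts on this group as multiplication by a positive unit. A $k$-ray is specified by the coordinates in $\{\pi<k\}$, so this unit depends on $t$ only through $\pi$. We denote it by $\lambda_\varphi(C,\pi)\in U_n$. It is multiplicative in $\varphi$.

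\begin{proposition}\label{prop:linear}
For each $\varphi\in\Aut(X)$ there is a homomorphism $\ind(\varphi)\colon\Hom(\Gamma,\Z)\to U_n$ such that, for every cylinder,
\[
\lambda_\varphi(C,\pi)=\ind(\varphi)\bigl([K:C]\,\pi\bigr).
\]
\end{proposition}

The proof expresses $\lambda_\varphi$ as a count of configurations, in the manner of the Welch indices of \cite{Hedlund}.

\begin{proof}
Fix a symbol $0$. Permutations of the alphabet have $\lambda=1$, so after composing with one we may assume that $\varphi$ fixes the constant configuration $0$. Let $B\subset\Gamma$ be a finite symmetric set containing the origin such that $(\varphi^{\pm1}x)(u)$ depends only on $x|_{u+B}$.

We use the following counting principle. If $\Delta$ and $\Delta^+$ are finite and $\Delta+B\subset\Delta^+$, then
\begin{equation}\label{eq:balance}
\#\{x\mid x=0\text{ outside }\Delta^+,\ \varphi x=0\text{ on }\Delta\}=n^{|\Delta^+|-|\Delta|}.
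\end{equation}
Indeed, embed $\Delta^+$ in a large torus $\Gamma/\Lambda$. Since $\varphi$ permutes $X^\Lambda$, the proportion of $x\in X^\Lambda$ with $\varphi x=0$ on $\Delta$ is $n^{-|\Delta|}$. This condition depends only on $x|_{\Delta^+}$, which gives \eqref{eq:balance}.

Given $\pi$, choose an integer $\rho\ge1$ with $|\pi|\le\rho$ on $B$, and set
\[
W_\pi=\{x\in X\mid x=0\text{ on }\{\pi<-\rho\},\ \ \varphi x=0\text{ on }\{\pi\ge0\}\}.
\]
Applying $\varphi^{-1}$ shows that these $x$ also vanish on $\{\pi\ge\rho\}$. Thus $W_\pi$ is an SFT over the group $K$. It consists of the configurations supported on the strip $\{-\rho\le\pi<\rho\}$ which obey the local rules $(\varphi x)(u)=0$ for $0\le\pi(u)<2\rho$.

The ray $\{x\in X^C\mid x=0\text{ on }\{\pi<-\rho\}\}$ has class $n^{\rho[K:C]}$. Membership in its image under $\varphi$ depends only on the coordinates in $\{\pi<0\}$, so the image is a finite union of $0$-rays. Each of these has class $1$ and contains exactly one point vanishing on $\{\pi\ge0\}$. Therefore
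\begin{equation}\label{eq:welch}
|W_\pi^C|=\lambda_\varphi(C,\pi)\,n^{\rho[K:C]} .
\end{equation}

\emph{Step 1: dependence on $C$.} We show that $\lambda_\varphi(C,\pi)=\lambda_\varphi(K,\pi)^{[K:C]}$. This is vacuous for $d=1$, so let $d\geq 2$. Suppose that $C=C_0\oplus\Z u$ with $u\neq 0$, and put $C_j=C_0\oplus\Z ju$ for $j\geq 1$. The system $(W_\pi^{C_0},\sigma_u)$ is a one-dimensional SFT, so $|W_\pi^{C_j}|=\tr T^j$ for some matrix $T$. Let $T'$ be the corresponding matrix for $\varphi^{-1}$. By \eqref{eq:welch},
\[
\tr(T\otimes T')^j=n^{2\rho[K:C]j}\qquad\text{for all }j\ge1 .
\]
Hence $T\otimes T'$ has exactly one nonzero eigenvalue, counted with multiplicity. The same is then true of $T$. So $\tr T^j=(\tr T)^j$, which says that $\lambda_\varphi(C_j,\pi)=\lambda_\varphi(C,\pi)^j$. Any finite-index subgroup of $K$ is reached from $K$ by steps of this kind, and the claim follows.

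Define a real function $f$ on $\Hom(\Gamma,\Z)$ by $f(k\pi)=k\log_n\lambda_\varphi(\ker\pi,\pi)$, for $\pi$ surjective and $k\ge0$. It remains to show that $f$ is additive.

\emph{Step 2: $f$ is odd.} We work in $X^K=A^\Z$ and apply \eqref{eq:balance} with $\Delta=[0,L]$ and $\Delta^+=[-\rho,L+\rho]$, for large $L$. The configurations being counted vanish on $[\rho,L-\rho]$. Cutting in the middle identifies them with pairs consisting of a point of $W_\pi^K$ and a point of $W_{-\pi}^K$ moved to position $L$. By \eqref{eq:welch},
\[
n^{2\rho}=n^{\rho+f(\pi)}\,n^{\rho+f(-\pi)} .
\]
Thus $f(-\pi)=-f(\pi)$, and $f$ is additive on each line.

\emph{Step 3: triangles.} It now suffices to prove that $\sum f(\xi_i)=0$ whenever $\xi_1+\xi_2+\xi_3=0$ with $\xi_1,\xi_2$ independent. Restricting to the points fixed by $\ker\xi_1\cap\ker\xi_2$, we may assume that $d=2$. Write $\xi_i=k_i\pi_i$ with $k_i>0$ and $\pi_i$ surjective, and use the same $\rho$ for all three. Put $\ell_1=\pi_1$, $\ell_2=\pi_2$ and $\ell_3=\pi_3+L$, and consider the triangles
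\[
\Delta=\{u\mid\ell_i(u)\ge0\text{ for all }i\},\qquad\Delta^+=\{u\mid\ell_i(u)\ge-\rho\text{ for all }i\}.
\]
The side vectors of a triangle add up to zero, so its side lengths in lattice units are proportional to $k_1,k_2,k_3$. Thus the $i$th side of $\Delta$ contains $ck_iL+O(1)$ lattice points, for a constant $c>0$, and
\[
|\Delta^+|-|\Delta|=\rho cL\sum k_i+O(1).
\]

A configuration counted in \eqref{eq:balance} vanishes wherever all $\ell_i\ge\rho$. It is therefore supported on the three strips $\Delta^+\cap\{-\rho\le\ell_i<\rho\}$. Remove neighborhoods of the corners of size independent of $L$. What remains on the $i$th strip is, after translation, a word of length $ck_iL+O(1)$ obeying the local rules of the one-dimensional SFT $W_{\pi_i}$.

Such words are counted by a transfer matrix whose nonzero spectrum is determined by the periodic points of $W_{\pi_i}$. By Step 1 and \eqref{eq:welch}, its only nonzero eigenvalue is $n^{\rho+f(\pi_i)}$. Taking logarithms in \eqref{eq:balance}, we obtain
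\[
\rho cL\sum k_i\ \le\ cL\sum k_i\bigl(\rho+f(\pi_i)\bigr)+o(L).
\]
Hence $\sum f(\xi_i)\ge0$. Replacing $\varphi$ by $\varphi^{-1}$ replaces $f$ by $-f$ and gives the opposite inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
Identify $\Hom(\Hom(\Gamma,\Z),U_n)$ with $\Gamma\otimes U_n$. By Proposition~\ref{prop:linear}, $\ind$ is a homomorphism whose kernel is $\Inert(X)$. On $X^K$, translating a factor of size $p$ by $v$ multiplies the class of every ray by $p^{\pi(v)}$. So this automorphism has index $v\otimes p$, and $\ind(\sigma^a)=a$.
\end{proof}

\section{Extending Permutations of Periodic Points}\label{sec:construct}

\subsection{Exchanging Two Orbits}

Let $X$ be an SFT and $\Lambda$ a lattice. Fix a set $D$ of coset representatives for $\Lambda$, and call the sets $D+u$, $u\in\Lambda$, \emph{blocks}. For $x,y\in P_\Lambda$, let $\Sigma(x,y)$ be the set of configurations which agree on each block with $x$ or with $y$. We say that $x$ and $y$ are \emph{adjacent} if
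\begin{enumerate}
\item they lie in different orbits;
\item $\Sigma(x,y)\subset X$; and
\item the set-valued function $u\mapsto\{x(u),y(u)\}$ on $\Gamma$ has stabilizer exactly $\Lambda$.
\end{enumerate}
Write $(x\ y)$ for the permutation which exchanges $\sigma_vx$ with $\sigma_vy$ for all $v$ and fixes all other points. The next lemma is a version of the marker method of \cite{Hedlund}. Its involution is a product of commuting local maps, or gates in the terminology of \cite{Salo}.

\begin{lemma}\label{lem:swap}
If $x,y\in P_\Lambda$ are adjacent, there is an inert involution $\tau$ of $X$ which agrees with $(x\ y)$ on $P_M$ for every lattice $M$ with $[\Gamma:M]\le[\Gamma:\Lambda]$.
\end{lemma}

\begin{proof}
Put $\Sigma=\Sigma(x,y)$, a closed $\Lambda$-invariant set. We first show that the sets $\sigma_v\Sigma$, $v\in\Gamma/\Lambda$, are pairwise disjoint. Suppose that $z\in\Sigma\cap\sigma_v\Sigma$ with $v\notin\Lambda$. By (3), there is $u$ for which the sets $\{x(u),y(u)\}$ and $\{x(u+v),y(u+v)\}$ differ. On $u+\Lambda$, the values of $z$ lie in both sets. Hence the sets meet in exactly one symbol, and at least one of them has two elements. In the corresponding description of $z$, the same choice must be made on every block. So $z$ is $\Lambda$-periodic, and lies in both $\{x,y\}$ and $\{\sigma_vx,\sigma_vy\}$. This is impossible by (1), since $x$ and $y$ have stabilizer $\Lambda$.

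In particular, every point of $\Sigma$ has stabilizer contained in $\Lambda$, with equality only for $x$ and $y$. By compactness there is a cube $B$ such that no pattern on $B$ occurs in two of the sets $\sigma_v\Sigma$. The same then holds for every translate of $B$.

For large $R$, let $\Omega$ be the union of the blocks meeting $[-R,R]^d$. Say that $z\in X$ is \emph{active at $v$} if it agrees on $\Omega+v$ with a point of $\sigma_{-v}\Sigma$. In that case $z$ shows one of two possible patterns on $D+v$. Let $\tau_v$ exchange these two patterns when $z$ is active at $v$, and do nothing otherwise. If $R$ is large compared with the forbidden patterns, then (2) shows that $\tau_v$ is an involution of $X$.

Suppose that $z$ is active at $v$ and $v'$, and that $D+v'$ meets $\Omega+v$. The cubes of radius $R$ about $v$ and $v'$ then overlap in a box with all sides at least $R-O(1)$. For large $R$ this box contains a translate of $B$, so $v-v'\in\Lambda$. Thus $D+v'$ is one of the translated blocks making up $\Omega+v$, and $\tau_{v'}z$ is still active at $v$.

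It follows that $\tau_{v'}$ never destroys an active site. Being an involution, it never creates one either. It also follows that the sets $D+v$ for distinct active sites are disjoint. So the maps $\tau_v$ commute, and for any $J\subset\Gamma$ the product $\tau_J=\prod_{v\in J}\tau_v$ is a well-defined continuous involution of $X$.

The map $\tau=\tau_\Gamma$ commutes with translations and exchanges $x$ with $y$. There are finitely many points outside the orbits of $x$ and $y$ whose stabilizer has index at most $[\Gamma:\Lambda]$. They form an invariant set disjoint from $\Sigma$. For large $R$ they are therefore active nowhere, and $\tau$ fixes them.

Finally, let $(C,t)$ be a cylinder, and present $X^C$ as an edge shift by passing to higher blocks. A $k$-ray is then specified by the coordinates in $\{\pi<k\}$. Its class depends only on $k$ and on the coordinates in $\{k-c\le\pi<k\}$, for a constant $c$. Let $U$ be a ray and write
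\[
\tau=\tau_{\{\pi<j\}}\,\tau_{\{\pi\ge j\}} .
\]
Both factors preserve $X^C$. For large $j$, the involution $\tau_{\{\pi\ge j\}}$ maps $U$ onto itself. The involution $\tau_{\{\pi<j\}}$ reads and changes only coordinates with $\pi<j+O(1)$. So for large $k$ it maps each $k$-ray onto a $k$-ray of the same class. Dividing $U$ into such rays gives $[\tau(U)]=[U]$. Thus $\tau$ is inert.
\end{proof}

\subsection{Permutations with Zero Gyration}

Put $Q=\Gamma/\Lambda$, and view points of $P_\Lambda$ as functions on $Q$. Let $\Gc_\Lambda$ be the graph on $P_\Lambda$ whose edges are the adjacent pairs and their translates.

\begin{lemma}\label{lem:generate}
If $\Gc_\Lambda$ is connected, then the permutations $(x\ y)$ for adjacent $x,y$ generate the kernel of $g_\Lambda$ in the group of shift-commuting permutations of $P_\Lambda$.
\end{lemma}

\begin{proof}
Lift a spanning tree of $\Gc_\Lambda/Q$ to $\Gc_\Lambda$. Its vertices $x_1,\dots,x_N$ are orbit representatives, and they identify the group of shift-commuting permutations with $Q^N\rtimes S_N$. The edges of the tree generate $S_N$.

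Every edge is a translate of some $\{x_i,\sigma_qx_j\}$ with $i\ne j$. Multiplying its permutation by the transposition of $i$ and $j$ gives an element of $Q^N$ with entries $q$ and $-q$ in these two positions and zeros elsewhere. Since $\Gc_\Lambda$ is connected, the elements $q$ which occur generate $Q$. Conjugating by $S_N$, we generate all of $\{(q_i)\mid\sum q_i=0\}\rtimes S_N=\ker g_\Lambda$. Conversely, each $(x\ y)$ lies in this kernel.
\end{proof}

\begin{lemma}\label{lem:connected}
The permutations $(x\ y)$ for adjacent $x,y\in P_\Lambda$ generate $\ker g_\Lambda$ in each of the following cases:
\begin{enumerate}
\item $X$ is a full shift, and $\Lambda$ is arbitrary;
\item $X$ has a safe symbol, and $[\Gamma:\Lambda]$ exceeds a constant $k_0$ depending only on $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a full shift with $Q$ trivial, any two distinct points of $P_\Lambda$ are adjacent. So assume that $Q$ is nontrivial and $P_\Lambda$ is nonempty, and let $0$ be a safe symbol. For $u\in Q$ and $a\ne0$, let $\delta_{u,a}$ be the function with value $a$ at $u$ and $0$ elsewhere. Its stabilizer in $Q$ is trivial.

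Suppose that $x\in P_\Lambda$ has at least two nonzero values, and that $x(u)=a\ne0$. Then $x$ is adjacent to $\delta_{u,a}$. Indeed, their supports have different sizes, all their mixtures lie in $X$ because $0$ is safe, and $u$ is the only point of $Q$ at which neither of them takes the value $0$. Since every point of $P_\Lambda$ has a nonzero value, $\Gc_\Lambda$ is connected as soon as all its vertices $\delta_{u,a}$ lie in one component. Moreover, for $u\ne u'$,
\begin{equation}\label{eq:link}
\text{$\delta_{u,a}$ and $\delta_{u',a'}$ are connected if some $x\in P_\Lambda$ has $x(u)=a$ and $x(u')=a'$.}
\end{equation}

Consider case (1). If $|Q|\ge3$, we may take $x$ in \eqref{eq:link} to have exactly one zero, which forces its stabilizer in $Q$ to be trivial. So $\Gc_\Lambda$ is connected. If $|Q|=2$ and $n\ge3$, then \eqref{eq:link} applies whenever $a\ne a'$, and in addition $\delta_{u,a}$ is adjacent to $\delta_{u,a'}$. Again $\Gc_\Lambda$ is connected. If $|Q|=n=2$, then $P_\Lambda$ is a single orbit and $\ker g_\Lambda$ is trivial.

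In case (2), let $X$ be defined by forbidden patterns on a finite set $E\subset\Gamma$. Call $q\in Q$ \emph{bad} if it lies in the image of $E-E$ or if $2q=0$. There are at most $|E-E|+2^d$ bad elements. Suppose that $\delta_{u,a}$ and $\delta_{u',a'}$ lie in $X$ and that $u-u'$ is not bad. Their superposition lies in $X$, because no translate of $E$ meets both supports. It has trivial stabilizer in $Q$, because no translation exchanges $u$ with $u'$. So \eqref{eq:link} applies.

Put $k_0=2(|E-E|+2^d)$. If $|Q|>k_0$, then for any $u,u'$ there is $u''$ such that neither $u-u''$ nor $u'-u''$ is bad. Any two vertices $\delta_{u,a}$ and $\delta_{u',a'}$ are then both connected to $\delta_{u'',a}$. Lemma~\ref{lem:generate} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:safe}]
Each $\kappa_\Lambda$ is a homomorphism. In Theorem~\ref{thm:main} we may therefore replace $w$ by $\sigma^{-a}w$ and assume that $a=0$. By Theorem~\ref{thm:index}, both statements are then about inert extensions. Their conditions are necessary by Theorem~\ref{thm:relations}.

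Conversely, suppose that $\kappa_\Lambda(w)=0$ for all $\Lambda\in\Lc$. List $\Lc$ in order of nondecreasing index. We construct inductively an inert automorphism agreeing with $w$ on the sets $P_M$ of an initial segment of the list. We start with the identity, which in Theorem~\ref{thm:safe} already handles all lattices of index at most $k_0$.

Let $\Lambda$ be the next lattice, let $\varphi$ be the automorphism constructed so far, and put $w'=\varphi^{-1}w$. By Theorem~\ref{thm:relations}, $\kappa_\Lambda(w')=0$. Every lattice $M$ properly containing $\Lambda$ occurs earlier in the list, so $s_M(w')=0$. Hence $g_\Lambda(w')=0$.

By Lemmas~\ref{lem:connected} and~\ref{lem:swap}, there is a product $\tau$ of inert involutions which agrees with $w'$ on $P_\Lambda$ and is the identity on $P_M$ for all earlier $M$. Replacing $\varphi$ by $\varphi\tau$ completes the inductive step.
\end{proof}

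\subsection{Making the Criterion Explicit}

Let $o_M(b)$ be the number of orbits with stabilizer $M$ in the full shift on $b$ symbols. These numbers are determined by the recursion $\sum_{M'\supset M}[\Gamma:M']\,o_{M'}(b)=b^{[\Gamma:M]}$.

\begin{lemma}\label{lem:partial}
Let $\psi\in\Aut(A^\Gamma)$ translate a factor of size $b$ by $v$ and fix the complementary factor. For lattices $M,M'$, let $v_{M,M'}\in\Gamma/(M\cap M')$ be the unique element congruent to $[\Gamma:M+M']\,v$ modulo $M$ and to $0$ modulo $M'$. Then
\begin{align*}
g_\Lambda(\psi)&=\sum_{M\cap M'=\Lambda}o_M(b)\,o_{M'}(n/b)\,v_{M,M'},\\
s_\Lambda(\psi)&=\sum_{M\cap M'=\Lambda}o_M(b)\,o_{M'}(n/b)\,\bigl([\Gamma:M+M']-[\Gamma:M+M'+\Z v]\bigr)\bmod 2 .
\end{align*}
\end{lemma}

\begin{proof}
Decompose the periodic points of the two factors into orbits. On a product $\Gamma/M\times\Gamma/M'$, all stabilizers equal $M\cap M'$. The orbits are indexed by $\Gamma/(M+M')$, on which $\psi$ acts as translation by $v$. Let $k$ be the order of this group and $e$ the order of $v$ in it. There are $k/e$ cycles, so the sign is $k-k/e$ modulo $2$. Write $ev=u+u'$ with $u\in M$ and $u'\in M'$. Then $\psi^e=\sigma_{u'}$ on the product, so each cycle contributes $u'$ to the gyration. The total is $(k/e)u'=v_{M,M'}$.
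\end{proof}

For $b=n$ this gives $s_\Lambda(\sigma_v)=0$ and $\kappa_\Lambda(\sigma_v)=N_\Lambda v$, which proves Corollary~\ref{cor:prime}.

\begin{corollary}
Problem~\ref{prob} is decidable for full shifts, uniformly in $d$ and $n$.
\end{corollary}

\begin{proof}
The given finite set lies in $X^{\Lambda_0}$ for some lattice $\Lambda_0$, and $X^{\Lambda_0}=P_\Lc$ for $\Lc=\{\Lambda\mid\Lambda\supset\Lambda_0\}$. The given permutation has finitely many shift-commuting extensions to $P_\Lc$. The restriction of $\sigma^a$ to $P_\Lc$ depends only on $a$ modulo $[\Gamma:\Lambda_0]$. So Theorem~\ref{thm:main} leaves finitely many cases to check.
\end{proof}

\begin{example}\label{ex:64}
Let $n=d=2$, and consider the $16$ points fixed by $2\Gamma$. There are two fixed points, one orbit for each of the three lattices $M_1,M_2,M_3$ of index two, and two orbits with stabilizer $2\Gamma$. So there are $2\cdot2^3\cdot(4^2\cdot2)=512$ shift-commuting permutations.

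Here $\kappa_{M_i}=g_{M_i}+s_\Gamma$ in $\Z/2$. Also $\kappa_{2\Gamma}=g_{2\Gamma}$, since each $s_{M_i}$ vanishes. The triples $(v\bmod M_i)_i$ are exactly the triples in $(\Z/2)^3$ with sum zero. By Corollary~\ref{cor:prime}, a permutation extends if and only if
\[
g_{M_1}+g_{M_2}+g_{M_3}=s_\Gamma\qquad\text{and}\qquad g_{2\Gamma}=0 .
\]
These conditions define a subgroup of index $2\cdot4$, and hence of order $64$.
\end{example}

\section{Further Questions}\label{sec:questions}

\subsection*{Other Shifts of Finite Type}
In dimension one, the converse to Theorem~\ref{thm:relations} holds for all mixing SFTs \cite{KRW2}. We used the safe symbol only to connect the graphs $\Gc_\Lambda$.

\begin{question}
Can one take $k_0=0$ in Theorem~\ref{thm:safe}? Which mixing conditions can replace the safe symbol?
\end{question}

\subsection*{Other Groups}
Signs and gyrations make sense for a shift over any group, with the gyration at a subgroup $\Lambda$ lying in the abelianization of $N(\Lambda)/\Lambda$. Lemma~\ref{lem:quotient} allows nonabelian $H$, but the induction in Section~\ref{sec:relations} uses the structure of lattices in $\Z^d$.

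\begin{question}
What is the answer to Problem~\ref{prob} for full shifts over free groups, or over torsion-free nilpotent groups?
\end{question}

\end{document}
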